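\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,textwidth=14.8cm,textheight=24.4cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\wh}{\widehat}
\newcommand{\m}{^{-1}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{A profinite Tits alternative for automorphism groups of free groups and RAAGs}
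\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every subgroup of $\Out(\F_n)$ is either virtually abelian or contains a free group of rank two all of whose finite index subgroups are congruence subgroups. In particular, every subgroup of $\Out(\F_n)$ that is not virtually abelian virtually maps onto every finite group.

For a right-angled Artin group $\A_\Gamma$, we show that a subgroup of $\Out(\A_\Gamma)$ without this last property is virtually solvable modulo its action on the blocks $\SL_m(\Z)$, $m\geq 3$, determined by $\Gamma$. We also treat outer automorphism groups of virtually special hyperbolic groups.

The finite quotients come from walls in hyperbolic free-by-free and surface-by-free groups. Arbitrary subgroups are reached by repeatedly replacing invariant free factors with finite groups.
\end{abstract}

By the Tits alternative of Bestvina, Feighn and Handel \cite{BFH2}, a subgroup of $\Out(\F_n)$ is either virtually abelian or contains a non-abelian free group. In general, a free subgroup says very little about the finite quotients of the group containing it. For example, $\SL_3(\Z)$ has many free subgroups, but its finite quotients are tightly constrained by the congruence subgroup property.

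One way to measure this is to say that a group \emph{involves all finite groups} if each finite group is a quotient of one of its finite index subgroups. This fails for $\SL_m(\Z)$, $m\geq3$. It holds for $\Out(\F_n)$, $n\geq 2$, by Grunewald--Lubotzky \cite{GrL}, and for mapping class groups by Masbaum--Reid \cite{MR}. It is one of four \emph{vastness} properties studied by Guirardel and Sale \cite{GS}. They determine the right-angled Artin groups (RAAGs) $\A_\Gamma$ for which $\Out(\A_\Gamma)$ has these properties, and they show that a McCool subgroup of $\Out(\F_n)$ has them unless it is virtually abelian.

These arguments use explicit generators, or a structural description of the group. Here we consider arbitrary subgroups. On the side of bounded cohomology, an alternative for all finitely generated subgroups of $\Out(\F_n)$ is due to Handel--Mosher \cite{HM}. We prove one for finite quotients, by showing that the free subgroup in the Tits alternative can be chosen to remain free after profinite completion.

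Let $G$ be finitely generated, with profinite completion $\wh G$. We say that $H<\Out(G)$ is \emph{profinitely free} if $H$ is free of rank two and the natural map $\wh H\to\Out(\wh G)$ is injective. Injectivity means that each finite index subgroup of $H$ contains the kernel of $H\to \Out(G/K)$ for some characteristic subgroup $K$ of finite index in $G$.

\begin{thmA}\label{thm:main}
Every subgroup of $\Out(\F_n)$ is either virtually abelian or contains a profinitely free subgroup.
\end{thmA}

\begin{corA}\label{cor:main}
Every subgroup of $\Out(\F_n)$ is either virtually abelian or involves all finite groups.
\end{corA}

Thus any group that does not involve all finite groups has only virtually abelian images in $\Out(\F_n)$. Theorem \ref{thm:main} would follow from the congruence subgroup property for $\Out(\F_n)$, which Asada proved for $n=2$ \cite{Asa}. We neither use nor prove that property.

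The analogous statement for $\Out(\A_\Gamma)$ must take account of $\SL_m(\Z)$. Recall that two vertices of $\Gamma$ are equivalent if the link of each lies in the star of the other, and that each equivalence class generates a free or a free abelian group. Let $\Out^0(\A_\Gamma)$ be the finite index subgroup generated by transvections and partial conjugations. If $n_1,\dots,n_k$ are the sizes of the abelian classes with at least three vertices, then the corresponding diagonal blocks of the action on the abelianisation give a homomorphism
$$\rho:\Out^0(\A_\Gamma)\to\prod_{i=1}^k\SL_{n_i}(\Z).$$
These blocks turn out to be the only obstruction.

\begin{thmA}\label{thm:raag}
Let $\Gamma$ be a finite graph and $H$ any subgroup of $\Out^0(\A_\Gamma)$. Then either $H$ involves all finite groups, or $H\cap\ker\rho$ is virtually solvable.
\end{thmA}

\begin{corA}\label{cor:raag}
For a finite graph $\Gamma$, the following are equivalent:
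\begin{itemize}
\item $\Gamma$ has no abelian equivalence class of size at least $3$;
\item every subgroup of $\Out(\A_\Gamma)$ is virtually solvable or involves all finite groups.
\end{itemize}
\end{corA}

The method also applies to many hyperbolic groups, including surface groups. Throughout, a \emph{special} group is the fundamental group of a compact special cube complex \cite{HW}.

\begin{thmA}\label{thm:hyp}
Let $G$ be a virtually special hyperbolic group. Then every non-abelian free subgroup of $\Out(G)$ contains a profinitely free subgroup.
\end{thmA}

Our source of finite quotients is the following result.

\begin{thmA}\label{thm:special}
Let $\phi_1,\dots,\phi_k\in\Out(G)$ be pairwise independent. Assume either that $G=\F_n$ and the $\phi_i$ are atoroidal and fully irreducible, or that $G$ is the fundamental group of a closed orientable hyperbolic surface and the $\phi_i$ are pseudo-Anosov.

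Then for all sufficiently large and divisible $N$, the hyperbolic group $G\rtimes\langle\phi_1^N,\dots,\phi_k^N\rangle$ is virtually special.
\end{thmA}

For $k=1$ this follows from Agol's theorem \cite{Ago} and the cubulations of Hagen--Wise \cite{HgW} and Dufour \cite{Duf}. Manning, Mj and Sageev \cite{MMS} cubulate surface-by-free groups arising from certain trees of homologous curves. Our wall descends from the cut-and-cross-join surfaces of Cooper--Long--Reid \cite{CLR}, and the idea of making two curves disjoint in a finite cover of the fibre appears in \cite{Duf}. The difficulty for $k\geq2$ is that the wall branches, and its branches have to be kept apart.

The paper is organised as follows. Section \ref{sec:prelim} contains preliminaries. In Section \ref{sec:cuts} we study the lifts of a simple closed curve, called cuts, through the Cannon--Thurston map. In Section \ref{sec:nested} we surround each cut with other cuts that hide everything except one direction. These families are assembled into a wall in Section \ref{sec:wall}, proving Theorem \ref{thm:special}.

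Section \ref{sec:base} deals with mapping class groups and with groups that fix no conjugacy class. A general subgroup of $\Out(\F_n)$ need not act in either way on any free factor. In Section \ref{sec:products} we reduce to these cases by an induction that passes through free products of finite groups, and we prove Theorem \ref{thm:main}. The remaining results are deduced in Section \ref{sec:raag}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Profinitely free subgroups}

\begin{lem}\label{lem:involve}
If $H<\Out(G)$ contains a profinitely free subgroup $H_0$, then $H$ involves all finite groups.
\end{lem}

\begin{proof}
A finite group $Q$ is a quotient of an open subgroup of $\wh{H}_0$. The kernel contains $\wh{H}_0\cap U$ for some open normal subgroup $U$ of $\Out(\wh G)$. So $Q$ is a quotient of a subgroup of the image of $H$ in $\Out(\wh G)/U$. Take the preimage of this subgroup in $H$.
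\end{proof}

Let $H$ be a free group of rank two acting on a finitely generated group $G$. We call the action \emph{rich} if $\wh{H'}\to\Out(\wh G)$ is injective for some rank two subgroup $H'<H$. A free subgroup of $\Out(G)$ lifts to $\Aut(G)$, and richness does not depend on the lift.

To \emph{shrink} $H$ is to replace it with a rank two subgroup. After shrinking, any given homomorphism defined on $H$ is either injective or trivial. If $H$ maps to a finite direct product with abelian kernel, then after shrinking it embeds in one factor.

A \emph{virtual retract} is a retract of a finite index subgroup. Examples are finitely generated subgroups of free and surface groups, which are also separable \cite{Hal,Sco}, and quasiconvex subgroups of special hyperbolic groups \cite{HW}.

\begin{lem}\label{lem:transfer}
Suppose that $H$ acts on $G$, that $A<G$ is an invariant virtual retract, and that $A\to B$ is an equivariant epimorphism.

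If the action on $B$ is rich, then so is the action on $G$.
\end{lem}

\begin{proof}
Shrink $H$ so that $\wh H\to\Out(\wh B)$ is injective. Let $r:G_1\to A$ be a retraction, with $G_1$ of finite index. Then $\wh A$ embeds in $\wh G$, and $r$ extends to $\wh G_1\to\wh A$. Suppose that $h\in\wh H$ acts on $\wh G$ as conjugation by $x$, and choose $m\geq 1$ with $x^m\in\wh G_1$. Since $x^m$ normalises $\wh A$, it acts on $\wh A$ in the same way as $r(x^m)$. So $h^m$ is inner on $\wh B$, and $h^m=1$. As $\wh H$ is torsion-free, $h=1$.
\end{proof}

\begin{rem}\label{rem:fi}
Let $G$ be non-elementary hyperbolic, and suppose that a lift of the free group $H<\Out(G)$ preserves a normal subgroup $G_0$ of finite index. Then $H\to\Out(G_0)$ is injective. Indeed, the centraliser of $G_0$ is finite, so only finitely many automorphisms of $G$ are the identity on $G_0$.
\end{rem}

We also need an inner version. A finitely generated residually finite group $G$ has \emph{property} (I) if each non-abelian free subgroup of $G$ contains a rank two subgroup $H$ such that $\wh H\to\wh G$ is injective.

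\begin{lem}\label{lem:I}
Finite groups and special hyperbolic groups have property \textup{(I)}. The property is preserved by graph products over finite graphs, in particular by free products.
\end{lem}

\begin{proof}
In a special hyperbolic group, a non-abelian free subgroup contains a quasiconvex subgroup of rank two, which is a virtual retract.

Graph products preserve residual finiteness \cite{Gre}. By induction on the graph, we may write $G=A*_L(L\times B)$, where $A,B$ have (I) and $L$ is a retract of $A$. Let $H<G$ be free of rank two. If it shrinks to a group that embeds in $A\times B$ under the natural map, we are done. So assume that $H$ lies in the kernel of this map. Then $H$ acts freely on the Bass--Serre tree, and its minimal subtree $T$ has finitely many orbits of pairs of adjacent edges.

As $L$ is separable in $A$, there are finite quotients $\bar A,\bar B$ such that none of these pairs is folded in the tree of $\bar A*_{\bar L}(\bar L\times\bar B)$. Then $T$ embeds in that tree, so $H$ embeds in this virtually free group. We conclude by Hall's theorem.
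\end{proof}

\subsection{Hyperbolic extensions}\label{sec:ext}

Let $G$ and $\phi_1,\dots,\phi_k$ be as in Theorem \ref{thm:special}. Let $\Lambda=\langle\phi_1,\dots,\phi_k\rangle$, and let $E$ be its preimage in $\Aut(G)$, so that
$$1\to G\to E\xrightarrow{\ p\ }\Lambda\to1 .$$
After replacing the $\phi_i$ by their $N_0$-th powers for a suitable $N_0$, the following hold.
\begin{itemize}
\item[(E1)] $\Lambda$ is free on the $\phi_i$, and the preimage in $E$ of any finitely generated subgroup of $\Lambda$ is hyperbolic \cite{FMo,DT1}.
\item[(E2)] Finitely generated subgroups of infinite index in $G$ are quasiconvex in $E$ \cite{DKL,DT2,MjR}.
\item[(E3)] The inclusion of $G$ extends continuously to the \emph{Cannon--Thurston map} $\pi:\partial G\to\partial E$ \cite{Mit}.
\end{itemize}
The group $E$ is torsion-free, it acts on $\partial G$, and $\pi$ is $E$-equivariant. We generate $E$ by generators of $G$ and lifts of the $\phi_i$, so that $p$ is $1$-Lipschitz. We write $d$ for the word metric, $\bar E=E\cup\partial E$, and $\Phi=\{\phi_1^{\pm1},\dots,\phi_k^{\pm1}\}$. The \emph{level} of $x\in E$ is $p(x)$.

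\subsection{Chains}

The following is a form of the local-to-global principle in a graph with $\delta$-thin triangles.

\begin{lem}\label{lem:chain}
Let $A_0,\dots,A_r$ be non-empty sets of vertices, and let $L>2D+4\delta$. Suppose that for $0<i<r$ we have $d(A_{i-1},A_i)\geq L$, and that every geodesic from $A_{i-1}$ to $A_{i+1}$ passes within $D$ of $A_i$.

Then every geodesic from $A_0$ to $A_r$ passes within $D+\delta$ of $A_{r-1}$. If also $d(A_{r-1},A_r)\geq L$, then it has length at least $L-D-\delta$ and passes within $D+2\delta$ of each $A_i$.
\end{lem}

\begin{proof}
Assume the first assertion for $A_0,\dots,A_i$, where $0<i<r$. Let $x\in A_0$. A shortest path from $x$ to $A_i$ has a point $w$ within $D+\delta$ of some $x'\in A_{i-1}$. Both $[x,w]$ and $[w,x']$ stay at distance at least $L-D-\delta$ from $A_i$. So $[x,x']$ stays at distance more than $D+2\delta$ from $A_i$.

For $z\in A_{i+1}$, the geodesic $[x',z]$ has a point within $D$ of $A_i$. This point is not $\delta$-close to $[x,x']$, so it is $\delta$-close to $[x,z]$. This proves the first assertion by induction, and the length bound follows. For the last one, given $z\in A_r$, find $z'\in A_{i+1}$ symmetrically and use the quadrilateral $x,x',z',z$.
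\end{proof}

\section{Cuts}\label{sec:cuts}

We keep the notation of Section \ref{sec:ext} until the end of Section \ref{sec:wall}. Realise $G$ as the fundamental group of a compact orientable hyperbolic surface of positive genus, with possibly empty geodesic boundary. Then $\partial G$ is a subset of the circle at infinity. Let $C<G$ be the cyclic group of a non-separating simple closed geodesic. Its axis divides $\partial G$ into two closed $C$-invariant sets $P^+,P^-$, with $P^+\cap P^-=\partial C$.

A \emph{cut} is a coset $xC\subset E$. Its \emph{level} is $p(x)$, its \emph{sides} are $xP^\pm$, and its \emph{ends} are the two points of $x\partial C$. A cut \emph{avoids} a subset of $\partial G$ if this subset misses one of its sides. It \emph{separates} two subsets if they miss different sides, and it separates two cuts if it separates their sets of ends. Two cuts are \emph{nested} if a side of one is disjoint from a side of the other.

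Since $C$ is maximal cyclic in $E$, distinct cuts have no common end. Distinct cuts of the same level are nested. At each level, only finitely many cuts have both sides of diameter greater than a given $\varepsilon>0$.

We also write $\partial C$ for $\pi(\partial C)$. The group $C$ acts freely, properly and cocompactly on $\Omega=\bar E\setminus\partial C$. We use two standard consequences.
\begin{itemize}
\item[(C1)] If $A_j$ are cuts with $d(A_j,C)\to\infty$, then after translating by elements of $C$ and extracting a subsequence, the sets $A_j$ converge to a point of $\partial E\setminus\partial C$.
\item[(C2)] Let $Z,Z'$ be disjoint closed subsets of $\Omega$. If $Z$ is compact, or if both are $C$-invariant, then all geodesics from $Z$ to $Z'$ pass within a bounded distance of $C$.
\end{itemize}

\begin{lem}\label{lem:leaf}
Let $b\neq b'$ be points of $\partial G$ with $\pi(b)=\pi(b')$.

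Then $\pi(b)$ has trivial stabiliser in $G$, and infinitely many cuts of level $1$ separate $b$ from $b'$.
\end{lem}

\begin{proof}
Suppose that $\pi(b)$ is the attracting point of $g\in G\setminus\{1\}$. One of $b,b'$, say $b$, is not the attracting point of $g$ in $\partial G$. Then $g^{-j}b$ tends to the repelling point, while $\pi(g^{-j}b)=\pi(b)$. This contradicts the continuity of $\pi$. In particular, $b$ and $b'$ are not ends of cuts.

If the second assertion fails, a half of the hyperbolic geodesic $(b,b')$ lies in a single complementary region $Y$ of the lifts of our curve. The stabiliser $G_Y$ acts cocompactly on $\bar Y$ and has infinite index in $G$. Translating by $G_Y$ and taking a limit, we find two distinct points of $\partial G_Y$ with the same image under $\pi$. This contradicts (E2).
\end{proof}

In particular, $\pi\m(\partial C)=\partial C$. The next lemma says that the position of a cut in $\bar E$ controls where it divides $\partial G$, uniformly over all levels. Its proof uses Mitra's ladders \cite{Mit}.

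\begin{lem}\label{lem:local}
\begin{enumerate}
\item Let $\xi\in\partial G$, and let $V$ be a neighbourhood of $\pi(\xi)$ in $\bar E$. Then $\xi$ has a neighbourhood that is avoided by every cut $A$ with $A\cap V=\emptyset$.
\item Let $A_j$ be cuts of bounded level converging to $\eta\in\partial E$, and let $A_j'$ be cuts missing a fixed neighbourhood of $\eta$. Then $A_j$ and $A_j'$ are nested for large $j$.
\item At each level, the cuts not nested with $C$ form finitely many $C$-orbits.
\end{enumerate}
\end{lem}

\begin{proof}
For distinct $\alpha,\beta\in\partial G$, let $\ell(\alpha,\beta)$ be the set of $x\in E$ such that $1$ lies on a geodesic of $G$ from $x\m\alpha$ to $x\m\beta$. Each generator $t$ of $E$ acts on $G$ as a quasi-isometry fixing $1$. So if $x\in\ell(\alpha,\beta)$, then $xtg\in\ell(\alpha,\beta)$ for some $g\in G$ of bounded length.

Hence any $x\in\ell(\alpha,\beta)$ is the last term of a sequence $x_0,\dots,x_m$ in $\ell(\alpha,\beta)$, with $x_0\in G$ and $d(x_i,x_{i+1})\leq\kappa$, that projects to a geodesic of $\Lambda$. Here $\kappa$ is a constant. This sequence is a uniform quasigeodesic, and
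$$|x_i|\geq\max(i,|x_0|-\kappa i)\geq |x_0|/(\kappa+1).$$
If $\alpha,\beta\to\xi$, then $x_0\to\xi$ in $G\cup\partial G$, so $x_0\to\pi(\xi)$ in $\bar E$. By the estimate, $x\to\pi(\xi)$ as well.

Suppose that a cut $A$ does not avoid an open neighbourhood $O$ of $\xi$. Its sides have no isolated points, so $O$ contains distinct points $\alpha,\beta$, one in each side. Every geodesic of $G$ from $P^+$ to $P^-$ passes uniformly close to $C$, so $A$ comes uniformly close to $\ell(\alpha,\beta)$. If $O$ is small, this forces $A$ to meet $V$. This proves (1).

For (2), after extracting a subsequence we may write $A_j=xg_jC$ with $x$ fixed and $g_j\in G$. The axes of the $g_jCg_j\m$ leave every compact set. Extracting again, one side of $A_j$ converges to a point $\xi$, and $\pi(\xi)=\eta$ by (E3). Now apply (1).

Finally, (3) follows from (2) and (C1), since the cuts within a given distance of $C$ form finitely many $C$-orbits.
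\end{proof}

For $\phi\in\Phi$, let $\Xi_\phi$ be the set of points of $\partial E\setminus\partial C$ that are limits of cuts not nested with $C$, of levels $\phi^{N_j}$ with $N_j\to+\infty$. It is $C$-invariant and closed in $\Omega$.

\begin{lem}\label{lem:Xi}
The sets $\Xi_\phi$ are pairwise disjoint, and they contain no fixed point of a non-trivial element of $G$.
\end{lem}

\begin{proof}
It suffices to show that the levels along a geodesic ray from $1$ to $\eta\in\Xi_\phi$ converge to $\phi^{+\infty}\in\partial\Lambda$. Let $A_j\to\eta$ be as in the definition, and let $a_j\in A_j$ be closest to $1$.

If the claim fails, there is $m$ such that the ray has points arbitrarily far out whose level does not begin with $\phi^m$. The geodesics $[1,a_j]$ follow the ray for longer and longer, and they end at level $\phi^{N_j}$. So for a fixed $m'>m$, they contain points $x_j$ of level $\phi^{m'}$ with $|x_j|\to\infty$. Then $x_j\to\eta$, so $d(x_j,C)\to\infty$. Also $d(x_j,A_j)\geq N_j-m'$.

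After extraction, $x_j\m C$ and $x_j\m A_j$ converge to points of $\partial E$. These points are distinct, because a geodesic from $x_j\m$ to $x_j\m a_j$ passes through $1$. By Lemma \ref{lem:local}(2), $C$ and $A_j$ are nested for large $j$, a contradiction.
\end{proof}

\section{Nested families of cuts}\label{sec:nested}

This section builds the pieces of the wall. The point of assertion (2) below is that, seen from any cut of the family, all adjacent cuts lie in a prescribed set of directions.

\begin{prop}\label{prop:family}
Let $\phi\in\Phi$ and $L>0$, and let $Z^\pm$ be $C$-invariant neighbourhoods of $\Xi_{\phi^{\pm1}}$ in $\Omega$.

Then for all large $N$ there are $y\in E$ of level $\phi^N$ and a finite index subgroup $R<G$, containing $C$ and $yCy\m$, such that the family $\calS=\{rC,\ ryC\mid r\in R\}$ has the following properties.
\begin{enumerate}
\item Distinct cuts of $\calS$ are nested and at distance at least $L$.
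\item Let $xC$ and $A$ be distinct cuts of $\calS$ that no cut of $\calS$ separates. Then $x\m A\subset Z^+$ if $x$ has level $1$, and $x\m A\subset Z^-$ if $x$ has level $\phi^N$.
\end{enumerate}
\end{prop}

It is enough to show that every infinite set of integers contains a suitable $N$, so we extract subsequences freely.

Choose open $C$-invariant neighbourhoods $U^\pm$ of $\Xi_{\phi^{\pm1}}$ whose closures in $\Omega$ lie in the interior of $Z^\pm$, and set
$$X^\pm=\partial G\setminus\big(\partial C\cup\pi\m(U^\pm)\big).$$
These sets are compact modulo $C$, and by Lemma \ref{lem:Xi} we can take them non-empty. By (C1), after increasing $L$,
\begin{equation}\label{eq:far}
\text{a cut at distance $\geq L$ from $C$ with an end in $\pi\m(U^\pm)$ lies in $Z^\pm$.}
\end{equation}
We will hide $X^\pm$ from $C$ behind finitely many orbits of cuts.

\subsection{Hiding a compact set}

Fix a metric on $\bar E$ inducing its topology. For $\xi\in X^+$, choose $\varepsilon>0$ such that the $3\varepsilon$-ball about $\pi(\xi)$ misses $\Xi_\phi\cup\partial C$. Let $O_\xi$ be an open neighbourhood of $\xi$ given by Lemma \ref{lem:local}(1) for the $\varepsilon$-ball.

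\begin{lem}\label{lem:hide}
Let $\xi\in X^+$, and let $Y\subset\partial E$ be a finite union of $C$-orbits containing $\partial C$. After extraction, there are elements $y_N$ of level $\phi^N$ such that
\begin{itemize}
\item $y_NC$ is nested with $C$ and separates $O_\xi$ from $\partial C$;
\item $y_N$ and $y_N\m$ converge to points of $\partial E\setminus Y$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $\xi'\in\partial C$. Since $Y$ is countable, there is $r\in(\varepsilon,2\varepsilon)$ such that no point of $Y$ is at distance exactly $r$ from $\pi(\xi)$.

Take $t$ of level $\phi^N$ and a geodesic $\gamma$ of $G$ from $t\m\xi'$ to $t\m\xi$. The path $t\gamma$ joins $\pi(\xi')$ to $\pi(\xi)$ and stays at word distance at least $N$ from $1$. So its steps become uniformly small in $\bar E$ as $N$ grows. After extraction, we can therefore choose $x_N\in t\gamma$ such that
$$x_N\to\eta,\qquad x_N\m\to\zeta,\qquad x_N\m\xi\to b,\qquad x_N\m\xi'\to b',$$
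where $\eta$ is at distance $r$ from $\pi(\xi)$. We have $b\neq b'$, since a geodesic from $x_N\m\xi$ to $x_N\m\xi'$ passes through $1$. As $\eta$ differs from $\pi(\xi)$ and $\pi(\xi')$, the convergence property of the action on $\partial E$ gives $\pi(b)=\pi(b')=\zeta$.

By Lemma \ref{lem:leaf}, infinitely many cuts $gC$ with $g\in G$ separate $b$ from $b'$, and distinct cuts give points $g\m\zeta$ in distinct $C$-orbits. Choose one with $g\m\zeta\notin Y$, and set $y_N=x_Ng$. Then $y_N\to\eta$ and $y_N\m\to g\m\zeta$.

For large $N$, the cut $y_NC$ separates $\xi$ from $\xi'$. These cuts converge to $\eta\notin\Xi_\phi\cup\partial C$, so they are eventually nested with $C$, and in particular avoid $\partial C$. They eventually miss the $\varepsilon$-ball about $\pi(\xi)$, so they avoid $O_\xi$.
\end{proof}

Cover $X^+$ by the $C$-translates of finitely many $O_\xi$, and apply the lemma to each in turn. Do the same for $X^-$ and $\phi\m$, and invert the resulting elements. Each time, add to $Y$ the orbits of all limits already obtained. This gives elements $y_1,\dots,y_q$ of level $\phi^N$, with $q$ independent of $N$, such that:
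\begin{itemize}
\item[(a)] each $y_iC$ is nested with $C$;
\item[(b)] each point of $X^\pm$ is separated from $\partial C$ by a cut $zy_i^{\pm1}C$ with $z\in C$;
\item[(c)] as $N\to\infty$, the $y_i$ converge to points of $\Omega$ in distinct $C$-orbits, and so do the $y_i\m$.
\end{itemize}

\subsection{The group generated by the hiding cuts}

Let $B<G$ be generated by $C$ and the elements $y_izy_j\m$ with $z\in C$. It is finitely generated. Set $y=y_1$ and $\calS_0=\{bC,\ byC\mid b\in B\}$. Note that $\calS_0$ contains all the cuts $zy_iC$ and $yzy_i\m C$.

\begin{lem}\label{lem:S0}
For large $N$, distinct cuts of $\calS_0$ are nested and at distance at least $L$.
\end{lem}

\begin{proof}
Consider the graph with vertex set $\calS_0$ whose edges are the $B$-translates of the pairs $\{C,y_iC\}$. It is connected, since the generators of $B$ preserve the component of $C$. The neighbours of a vertex $xC$ have the form $xzy_iC$ if $x$ has level $1$, and $xzy_i\m C$ otherwise, with $z\in C$.

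By (c), the limits of the $y_i$ have compact neighbourhoods in $\Omega$ whose $C$-translates are pairwise disjoint. For large $N$ these neighbourhoods contain the cuts $y_iC$. The same holds for the $y_i\m$. By (C2) there is $D$, independent of $N$, such that every geodesic between two distinct neighbours of a cut passes within $D$ of that cut. Neighbouring cuts are at distance at least $N$. So for large $N$, Lemma \ref{lem:chain} applies to every path $A_0,\dots,A_r$ without backtracking. In particular $d(A_0,A_r)\geq N-D-\delta\geq L$ when $r\geq1$.

If $r$ is even, $A_0$ and $A_r$ have the same level, so they are nested. If $r=1$, they are nested by (a). Suppose that for arbitrarily large $N$ there is a path with $r\geq 3$ and $A_0,A_r$ not nested. Translate it by an element of $E$ so that $A_2=C$. Then $A_0$ has level $1$, and by (C1) we may assume that $A_0\to\eta\notin\partial C$. Geodesics between points near $\eta$ stay far from $C$, whereas geodesics from $A_0$ to $A_r$ pass within $D+2\delta$ of $C$. So $A_r$ misses a fixed neighbourhood of $\eta$. This contradicts Lemma \ref{lem:local}(2).
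\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:family}]
Fix $N$ as in Lemma \ref{lem:S0}. Call a pair of distinct cuts bad if they are not nested or are at distance less than $L$. By Lemma \ref{lem:local}(3), the cuts of level $1$ or $\phi^N$ that form a bad pair with $C$ or with $yC$ lie in finitely many $B$-orbits. By Lemma \ref{lem:S0}, these orbits have representatives $gC$ or $gyC$ with $g\in G\setminus B$. As $B$ is separable, some finite index subgroup $R\supset B$ contains none of these finitely many $g$. This gives (1).

For (2), we may assume that $x=1$ or $x=y$. Suppose that $x=1$. If $A$ had an end in $X^+$, then by (b) some $zy_iC\in\calS$ would separate this end from $\partial C$. Being nested with $A$, it would separate $A$ from $C$. So the ends of $A$ lie in $\pi\m(U^+)$, and $A\subset Z^+$ by \eqref{eq:far}. If $x=y$, argue in the same way with the cuts $zy_i\m C\in y\m\calS$.
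\end{proof}

\section{A wall in the extension}\label{sec:wall}

Let $\Lambda_N=\langle\phi_1^N,\dots,\phi_k^N\rangle$ and $E_N=p\m(\Lambda_N)$. We deduce Theorem \ref{thm:special} from the following statement.

\begin{prop}\label{prop:wall}
For all large $N$, the group $E_N$ has a quasiconvex subgroup of codimension one.
\end{prop}

\subsection{Constructing the wall}

Fix three distinct points $\theta_1,\theta_2,\theta_3\in\partial G$ that are not ends of cuts. Say that $x\in E$ \emph{lies in} the side of a cut that contains at least two of the $x\theta_i$. A cut separates two elements of $E$ if they lie in different sides. At each level, only finitely many cuts separate two given elements, since the sides of such cuts have diameter bounded below.

Fix $g\in G$ whose two fixed points are separated by $C$. There is $r_0$ such that any cut of level $1$ separating $g^j$ from $g^{j+1}$ comes within $r_0$ of $g^j$. Let $Z_0$ be the union of the $C$-translates of the closure of $\langle g\rangle$ in $\bar E$. It is a closed subset of $\Omega$.

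By Lemma \ref{lem:Xi}, the $\Xi_\phi$ have closed $C$-invariant neighbourhoods $Z_\phi$ in $\Omega$ that are disjoint from each other and from $Z_0$. By (C2), there is $D$ such that geodesics between any two of these $2k+1$ sets pass within $D$ of $C$. Fix $L>3D+4\delta+r_0$.

For large $N$, Proposition \ref{prop:family} applied to $\phi_i$, $Z_{\phi_i^{\pm1}}$ and $L$ gives a group $R_i$ and a family $\calS_i$. The cuts of $\calS_i$ are pairwise nested, and only finitely many lie between two given ones. So they are the edges of an $R_i$-tree $T_i$, in which two edges are adjacent exactly when no third cut separates them (Dunwoody's construction, see \cite{DD}).

An \emph{oriented cut} is a cut with a chosen side. We orient the cuts incident to a vertex $w$ of $T_i$ by choosing the side facing away from $w$. These sides are pairwise disjoint. The stabiliser of $w$ in $R_i$ is finitely generated, since edge stabilisers are cyclic. It has infinite index in $G$, since it preserves the set of ends of the cuts at $w$, which is not dense in $\partial G$. By (E2), the union of the cuts at $w$ is quasiconvex in $E$.

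We define a bipartite $E_N$-graph $\calW$. Vertices of the first kind are the oriented cuts contained in $E_N$. Vertices of the second kind are \emph{pieces}: symbols $x\cdot w$, where $x\in E_N$ and $w$ is a vertex of some $T_i$, subject to $xr\cdot w=x\cdot rw$ for $r\in R_i$. Such a piece has \emph{type} $i$ and \emph{level} $p(x)$. It is joined to the $x$-translates of the oriented cuts at $w$.

The group $R_i$ acts transitively on the cuts of each of the two levels in $\calS_i$, and it contains their stabilisers. It follows that
\begin{quote}
an oriented cut of level $u$ is adjacent to exactly two pieces of type $i$: one of level $u$ and one of level $u\phi_i^{-N}$.
\end{quote}
If the cut is $xC$, the other cuts of these two pieces lie in $xZ_{\phi_i}$ and $xZ_{\phi_i\m}$ respectively.

Let $W$ be the component of $\calW$ containing $(C,P^+)$, and let $K$ be its stabiliser in $E_N$. Since $\calW/E_N$ is finite, so is $W/K$.

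\begin{lem}\label{lem:K}
The subgroup $K$ is quasiconvex in $E_N$. No cut appears in $W$ with both orientations. Every cut $A\neq C$ of $W$ satisfies $d(A,g^j)>d(C,g^j)+r_0$ for all $j\in\Z$.
\end{lem}

\begin{proof}
Let $A_0,\dots,A_r$ be the cuts along a path in $W$ without backtracking, with $r\geq 1$. By the choice of $D$ and $L$, Lemma \ref{lem:chain} applies. So $d(A_0,A_r)\geq L-D-\delta$, which gives the second assertion.

Moreover, a geodesic from $A_0$ to $A_r$ passes close to each $A_i$, and consecutive cuts belong to a common piece. The pieces are uniformly quasiconvex, so the union of the cuts of $W$ is quasiconvex in $E$. It consists of finitely many $K$-orbits. Hence $K$ is finitely generated and undistorted in $E$, and therefore in $E_N$.

Finally, take $A_0=A$ and $A_r=C$, and append the set $\{g^j\}\subset Z_0$. By the first assertion of Lemma \ref{lem:chain}, geodesics from $A$ to $g^j$ pass within $D+\delta$ of $C$. So $d(A,g^j)\geq d(C,g^j)+L-3(D+\delta)$.
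\end{proof}

\subsection{The wall separates}

\begin{proof}[Proof of Proposition \ref{prop:wall}]
Say that $x\in E$ is \emph{inside} a piece $P$ if it lies in none of the chosen sides of the cuts of $P$. These sides are disjoint, so
\begin{equation}\label{eq:one}
[x\text{ is inside }P]+\#\{\text{cuts of $P$ with $x$ in the chosen side}\}=1,
\end{equation}
where the bracket is $1$ if the statement holds and $0$ otherwise.

For $x\in E_N$, let $I_i(x)$ be the number of pieces of $W$ of type $i$ and level $p(x)$ that have $x$ inside. A point is inside at most one vertex of $T_i$, so even in $\calW$ there are at most $[G:R_i]$ such pieces. Let $n_u(x,x')$ be the number of cuts of $W$ of level $u$ that separate $x$ from $x'$.

Generate $E_N$ by the generators $s$ of $G$ and by lifts $t_i$ of the $\phi_i^N$. Define a cochain $\omega$ on its Cayley graph, with values in $\Z/2$, as follows. If $x$ has level $u$, set
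$$\omega(x,xs)=n_u(x,xs),\qquad \omega(x,xt_i)=I_i(x)+n_{u\phi_i^N}(x,xt_i).$$
Along a path from $x$ to $x'$ within level $u$, the sum of $\omega$ is $n_u(x,x')$. In particular $\omega$ vanishes on the relators of $G$.

Each remaining relator of $E_N=G\rtimes\Lambda_N$ gives a loop through $x$, $x'=xs$, $x't_i$ and $xt_i$, closed up within level $v=u\phi_i^N$. Modulo $2$, the sum of $\omega$ along this loop is
$$I_i(x)+I_i(x')+n_u(x,x')+n_v(x,x').$$
Each cut of $W$ of level $u$ or $v$ belongs to exactly one piece of type $i$ and level $u$. By \eqref{eq:one} applied to $x$ and to $x'$, each such piece contributes an even number to this sum. So $\omega$ is a cocycle, and it is the coboundary of a function $f:E_N\to\Z/2$.

The cochain $\omega$ is $K$-invariant, so a subgroup $K_0$ of index at most two preserves $f$. The support of $\omega$ consists of finitely many $K$-orbits. Indeed, for each edge only finitely many vertices of $\calW$ satisfy the conditions counted above, so the pairs formed by an edge and such a vertex lie in finitely many $E_N$-orbits. Those whose vertex is in $W$ then lie in finitely many $K$-orbits.

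By Lemma \ref{lem:K}, $C$ is the only cut of $W$ of level $1$ that can separate two powers of $g$. It separates $g^j$ from $g^{-j}$ for large $j$, so $f(g^j)\neq f(g^{-j})$. By the same lemma, $d(g^{\pm j},K)\to\infty$. Thus both level sets of $f$ contain points arbitrarily far from $K_0$, and $K_0$ has codimension one.
\end{proof}

\subsection{Specialness and congruence subgroups}

We use the following theorem of Groves and Manning \cite[Theorem D]{GM}, which generalises theorems of Agol and Wise: a hyperbolic group acting cocompactly on a CAT(0) cube complex, with quasiconvex and virtually special cell stabilisers, is virtually special.

\begin{lem}\label{lem:Q}
Every quasiconvex subgroup $Q$ of infinite index in $E_N$ is virtually special.
\end{lem}

\begin{proof}
The limit set of $Q$ is a proper subset of $\partial E_N$, so $Q\cap G$ has infinite index in the normal subgroup $G$. We split $Q$ by the argument of Bieri--Strebel \cite{BS}.

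Choose a finite presentation of $Q$ whose generators are lifts $s_1,\dots,s_m$ of a basis of $p(Q)$, together with a finite set $X\subset Q\cap G$. For some $r$, each relator is freely equal to a product of words $wx^{\pm1}w\m$, where $x\in X$ and $w$ is a word of length at most $r$ in the $s_i^{\pm 1}$. Let $Q_0$ be generated by all these elements $wxw\m$, and let $Q_i$ be generated by those for which also $|s_iw|\leq r$.

Form the multiple HNN extension of $Q_0$ in which $s_i$ conjugates $Q_i$ as it does in $Q$. It is generated by $X$ and the $s_i$, and the relators of $Q$ hold in it. So its natural map to $Q$ is an isomorphism. The groups $Q_0,Q_i$ are free, and quasiconvex by (E2). Apply the Groves--Manning theorem to the Bass--Serre tree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
By Proposition \ref{prop:wall} and Sageev's construction \cite{Sag}, $E_N$ acts cocompactly on a CAT(0) cube complex with no global fixed point. The cell stabilisers have infinite index, and they are quasiconvex by \cite[Corollary C]{GM}. We conclude by Lemma \ref{lem:Q} and the Groves--Manning theorem.
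\end{proof}

As in \cite{Asa}, congruence subgroups are obtained by controlling a profinite centraliser.

\begin{cor}\label{cor:schottky}
If $k=2$, then $\Lambda_N<\Out(G)$ is profinitely free for all large $N$.
\end{cor}

\begin{proof}
Since $G$ is finitely generated, $\wh E_N=\wh G\rtimes\wh\Lambda_N$. Virtually special hyperbolic groups are hereditarily conjugacy separable \cite{MZ}. By \cite[Proposition 3.2]{Min}, the centraliser in $\wh E_N$ of an element of $E_N$ is therefore the closure of its centraliser in $E_N$. In particular, the centraliser of $C$ lies in $\wh G$. If $h\in\wh\Lambda_N$ acts on $\wh G$ as conjugation by $x\in\wh G$, then $x\m h$ centralises $C$. So $h=1$.
\end{proof}

\section{Surfaces and atoroidal subgroups}\label{sec:base}

We collect here the cases at which the induction of the next section stops. From now on $H$ is free of rank two, unless stated otherwise.

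\begin{lem}\label{lem:mcg}
Let $S$ be a compact connected surface with $\chi(S)<0$, and let $H<\Out(\pi_1S)$ consist of mapping classes.

Then $H$ is rich.
\end{lem}

\begin{proof}
By Lemma \ref{lem:transfer} and Remark \ref{rem:fi}, we may assume that $S$ is oriented and, after shrinking, that $H$ preserves the orientation. We argue by induction on the complexity of $S$. By \cite{Iva}, either $H$ virtually fixes an essential curve, or it contains two independent pseudo-Anosov classes.

In the first case, after shrinking, $H$ maps with abelian kernel to the product of the mapping class groups of the complementary components. So it shrinks to a group that embeds in one of them, and we conclude by induction and Lemma \ref{lem:transfer}.

In the second case, cap each boundary component with a disc containing a cone point of order $7$. The resulting closed orbifold is hyperbolic, and its fundamental group $B$ is an equivariant quotient of $\pi_1S$. Let $B_0<B$ be a torsion-free characteristic subgroup of finite index. Our two classes lift to independent pseudo-Anosov classes of the corresponding closed surface. By Corollary \ref{cor:schottky} the action on $B_0$ is rich. Apply Lemma \ref{lem:transfer} twice.
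\end{proof}

\begin{lem}\label{lem:jsj}
Let $G$ be a special hyperbolic group, freely indecomposable relative to a finite, possibly empty, set of conjugacy classes.

If $H<\Out(G)$ fixes these classes, then $H$ is rich.
\end{lem}

\begin{proof}
By \cite[Theorem 4.6]{GL2}, a finite index subgroup of the stabiliser of these classes maps with abelian kernel to a product of mapping class groups. The map is given by restriction to the surface vertex groups of the relative cyclic JSJ decomposition. After shrinking, $H$ embeds in one factor. The vertex groups are quasiconvex, hence virtual retracts, so Lemmas \ref{lem:mcg} and \ref{lem:transfer} apply.
\end{proof}

\begin{lem}\label{lem:ator}
Let $H<\Out(\F_n)$, and suppose that no non-abelian subgroup of $H$ fixes a non-trivial conjugacy class.

Then $H$ is rich.
\end{lem}

\begin{proof}
Let $A$ be a non-trivial free factor of least rank whose conjugacy class is preserved by a non-abelian subgroup of $H$, and shrink $H$ into that subgroup. The map $H\to\Out(A)$ is injective, since its kernel fixes conjugacy classes. No finite index subgroup of $H$ preserves a proper free factor of $A$ or a non-trivial conjugacy class.

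By \cite[Theorem 2]{GH}, which in this case is due to Handel--Mosher and Uyanik, $H$ contains an atoroidal fully irreducible element of $\Out(A)$. The stabiliser of each of its laminations is virtually cyclic \cite{BFH1}, so it is independent from one of its conjugates in $H$. Apply Corollary \ref{cor:schottky} and Lemma \ref{lem:transfer}.
\end{proof}

\section{Free products}\label{sec:products}

Given a decomposition $G=G_1*\dots*G_k*\F_r$ with non-trivial factors $G_i$, let $\calG$ be the set of conjugacy classes of the $G_i$. We call $k+2r$ the \emph{complexity} of $(G,\calG)$. Let $\Out(G,\calG^{(t)})$ be the group of outer automorphisms that act on each $G_i$ as conjugation by an element of $G$. Our aim is the following result.

\begin{prop}\label{prop:products}
Suppose that each $G_i$ has property \textup{(I)}.

Then every free subgroup $H$ of rank two in $\Out(G,\calG^{(t)})$ is rich.
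\end{prop}

Taking $k=0$ and using the Tits alternative \cite{BFH2} gives Theorem \ref{thm:main}. Corollary \ref{cor:main} then follows from Lemma \ref{lem:involve}.

We use the terminology of \cite{GH}. The pair $(G,\calG)$ is \emph{sporadic} if $k+r\leq2$ and $r\leq1$. A free factor relative to $\calG$ is \emph{proper} if it is neither trivial, nor conjugate to some $G_i$, nor equal to $G$. An outer automorphism preserving $\calG$ is \emph{fully irreducible} if no non-zero power preserves the conjugacy class of a proper free factor. In the non-sporadic case, a finitely generated subgroup preserving $\calG$ either virtually preserves such a conjugacy class or contains a fully irreducible element \cite[Theorem 1]{GH}.

\subsection{Finite fillings}

A \emph{finite filling} of $(G,\calG)$ is a quotient
$$\bar G=G_1/M_1*\dots*G_k/M_k*\F_r,$$
where each $M_i$ is a proper normal subgroup of finite index in $G_i$. The group $\Out(G,\calG^{(t)})$ maps to $\Out(\bar G,\bar\calG^{(t)})$.

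\begin{lem}\label{lem:survive}
Suppose that $(G,\calG)$ is non-sporadic and that the $G_i$ are residually finite. Let $\theta\in\Out(G,\calG^{(t)})$ be fully irreducible.

Then $\theta$ has infinite order in $\Out(\bar G)$ for some finite filling $\bar G$.
\end{lem}

\begin{proof}
By \cite{FMa}, $\theta$ has an expanding train track representative $f:T\to T$. Here $T$ is a cocompact $G$-tree with trivial edge stabilisers whose non-trivial vertex stabilisers are the conjugates of the $G_i$. The map $f$ is equivariant with respect to a representative $\Theta$ of $\theta$, it sends vertices to vertices, and the paths $f^j(e)$ are reduced for every edge $e$, with lengths tending to infinity.

Call a turn \emph{taken} if it occurs in some $f^j(e)$. Let $Df$ be the induced map on germs of edges. Up to translation, every taken turn has the form $Df^j(\tau)$ for one of finitely many turns $\tau$. Suppose that $Df^j(\tau)=\{\epsilon,a\epsilon\}$, where $a\neq1$ fixes the vertex. Then $Df^{j+m}(\tau)$ has the same form, with $\Theta^m(a)$ in place of $a$, and $\Theta^m(a)$ is conjugate to $a$. So the elements $a$ arising from taken turns lie in finitely many conjugacy classes. Choose a finite filling in which they all survive.

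Let $\bar T$ be the quotient of $T$ by the kernel of $G\to\bar G$. It is a $\bar G$-tree, and no taken turn is folded in it. Some $f^j(e)$ contains two coherently oriented edges $e'$ and $ge'$. Then $g$ is hyperbolic and every turn of its axis is taken. The same holds for each $\Theta^m(g)$. So the translation length of $\Theta^m(g)$ is the same in $\bar T$ as in $T$, and it tends to infinity.
\end{proof}

One element of infinite order is enough, provided it is chosen deep enough in $H$.

\begin{lem}\label{lem:fill}
With $(G,\calG)$ as in Lemma \ref{lem:survive}, let $H<\Out(G,\calG^{(t)})$. Suppose that no non-abelian subgroup of $H$ preserves the conjugacy class of a proper free factor.

Then for some finite filling, the image of $H$ in $\Out(\bar G)$ contains a non-abelian free group.
\end{lem}

\begin{proof}
Consider any finite filling in which the image $\bar H$ has no non-abelian free subgroup. If $F<\bar G$ is a free characteristic subgroup of finite index, then $\Aut(\bar G)/\Inn(F)$ embeds in $\Out(F)$ and maps onto $\Out(\bar G)$ with finite kernel. So $\bar H$ is virtually abelian by \cite{BFH2}. Its rank $m$ is at most $2k+3r$, because $\Out(\bar G)$ acts with finite stabilisers on a contractible complex of at most this dimension \cite{GL1}.

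Let $a$ be a common multiple of the orders of the finite subgroups of $\GL_{2k+3r}(\Z)$. All $a$-th powers in $\bar H$ lie in the centraliser of a normal subgroup $\Z^m$ of finite index. By Schur's theorem, this centraliser has finite commutator subgroup. Hence
$$H'=\langle\,[x^a,y^a]\mid x,y\in H\,\rangle$$
has finite image in $\Out(\bar G)$.

The group $H'$ does not depend on the filling, and it is non-abelian. By \cite[Theorem 1]{GH}, applied to a rank two subgroup, it contains a fully irreducible element $\theta$. In the filling given by Lemma \ref{lem:survive} for $\theta$, the image of $H'$ is infinite. That filling is as required.
\end{proof}

When all the $G_i$ are finite, we will need one more fact.

\begin{lem}\label{lem:simple}
Suppose that $(G,\calG)$ is non-sporadic and that the $G_i$ are finite. Let $V$ be an infinite vertex group of a splitting of $G$ over finite groups.

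Then some element of infinite order in $V$ lies in a proper free factor of $G$.
\end{lem}

\begin{proof}
By Kurosh's theorem, $V$ is a free product of finite groups and copies of $\Z$. So it has a free factor that is either $\Z$ or a free product of two non-trivial finite groups. Let $c$ have infinite order in this factor. We can refine the given splitting to a $G$-tree with finite vertex stabilisers in which the axis of $c$ lies in the orbit of a single edge $e$, with trivial stabiliser.

Collapse all edges with non-trivial stabiliser. Vertex stabilisers remain finite, because each non-trivial finite subgroup of $G$ lies in a unique maximal one, which is its own normaliser. Now collapse the orbit of $e$. We get a tree with trivial edge stabilisers in which $c$ is elliptic. The group $G$ has no fixed point in it, since otherwise $G$ would be a one-edge graph of finite groups with trivial edge group, hence sporadic.
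\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition \ref{prop:products}]
We argue by induction on the complexity. For each value, we first treat the case where all $G_i$ are finite.

Consider decompositions $G=A_1*\dots*A_l*\F_s$, with $1\neq A_j\neq G$, such that each $G_i$ is conjugate into some $A_j$, and such that a non-abelian subgroup of $H$ preserves the conjugacy class of each $A_j$. The given decomposition is one of them. Choose one of least complexity $l+2s$, call it $\calF$, and shrink $H$ accordingly. We have $l+2s\leq k+2r$, with equality only if $\calF=\calG$. By minimality,
\begin{equation}\label{eq:min}
\text{no non-abelian subgroup of $H$ preserves a proper free factor of $(G,\calF)$}
\end{equation}
up to conjugacy.

With its induced decomposition, each $A_j$ has smaller complexity than $(G,\calG)$. If $H$ shrinks to a group that embeds in some $\Out(A_j)$, we conclude by induction and Lemma \ref{lem:transfer}. So we may assume that $H<\Out(G,\calF^{(t)})$. Each $A_j$ has (I) by Lemma \ref{lem:I}. There are three cases.

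\medskip\noindent\emph{Case 1: $(G,\calF)$ is sporadic.}
Then $G=A_1*A_2$ or $G=A_1*\Z$, and $H$ preserves the Bass--Serre tree of the corresponding one-edge splitting (see \cite[Section 1.4]{GS}). After shrinking, $H$ has a lift fixing an edge. This lift acts by inner automorphisms on the stabilisers $A,B$ of the two endpoints. The kernel of $H\to\Inn(A)\times\Inn(B)$ is trivial for an amalgam, and it embeds in the centre of $A$ for an HNN extension. So we may assume that $H$ embeds in $\Inn(A)$. Lift this embedding to $H\to A$, and use (I) to shrink $H$ so that $\wh H\to\wh A$ is injective.

Suppose that $h\in\wh H$ acts on $\wh G$ as conjugation by $x$. Then $x$ normalises $\wh A$ and $\wh B$. Factors of a free profinite product are malnormal \cite[Theorem 9.1.12]{RZ}, so $x\in\wh A\cap\wh B=\{1\}$. Thus the image of $h$ is central in $\wh A$. So $h$ is central in $\wh H$, and $h=1$.

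\medskip\noindent\emph{Case 2: $(G,\calF)$ is non-sporadic and some $A_j$ is infinite.}
By \eqref{eq:min} and Lemma \ref{lem:fill}, after shrinking, $H$ embeds in $\Out(\bar G,\bar\calF^{(t)})$ for a finite filling $\bar G$ of $(G,\calF)$. This pair has finite factors and complexity at most $k+2r$. If all $G_i$ are finite, then $\calF\neq\calG$ and the inequality is strict. So the induction hypothesis applies to $\bar G$, and Lemma \ref{lem:transfer} finishes this case.

\medskip\noindent\emph{Case 3: $(G,\calF)$ is non-sporadic and all $A_j$ are finite.}
Let $F<G$ be a free characteristic subgroup of finite index. If no non-abelian subgroup of $H$ fixes a conjugacy class of infinite order, apply Lemma \ref{lem:ator} to $F$, using Remark \ref{rem:fi} and Lemma \ref{lem:transfer}.

Otherwise, after shrinking, a lift of $H$ fixes an element $c$ of infinite order. By accessibility \cite{DD}, $G$ has a possibly trivial splitting over finite groups with a vertex group $V\ni c$ that does not split over a finite group relative to $c$. This subgroup is unique, so it is $H$-invariant. By Lemma \ref{lem:simple}, some $c'\in V$ of infinite order lies in a proper free factor. The kernel of $H\to\Out(V)$ preserves the conjugacy class of the smallest free factor containing $c'$. By \eqref{eq:min}, this kernel is trivial. In particular $V$ is non-elementary.

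Let $V_0\subset F$ be a characteristic subgroup of finite index in $V$, and choose $m\geq1$ with $c^m\in V_0$. The $V$-conjugates of $c^m$ form a finite set $\mathcal C$ of conjugacy classes of $V_0$. The free group $V_0$ is freely indecomposable relative to $\mathcal C$. Indeed, $V*_{\langle c\rangle}(\langle c\rangle\times\Z)$ is one-ended, and hence so is the preimage of $V_0$ under its retraction onto $V$. A free splitting of $V_0$ relative to $\mathcal C$ would extend to this preimage.

By Remark \ref{rem:fi}, $H$ embeds in $\Out(V_0)$, and after shrinking it fixes each class in $\mathcal C$. By Lemma \ref{lem:jsj}, its action on $V_0$ is rich. As $V_0$ is a virtual retract of $G$, Lemma \ref{lem:transfer} completes the proof.
\end{proof}

\section{RAAGs and hyperbolic groups}\label{sec:raag}

Let $\IA(\A_\Gamma)<\Out(\A_\Gamma)$ be the kernel of the action on the abelianisation.

\begin{prop}\label{prop:IA}
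Every free subgroup $H$ of rank two in $\IA(\A_\Gamma)$ is rich.
\end{prop}

\begin{proof}
We argue by induction on the number of vertices, using Lemma \ref{lem:transfer} at each step. If $\A_\Gamma$ has non-trivial centre, write $\A_\Gamma=\Z^m\times\A_{\Gamma'}$ with $\A_{\Gamma'}$ centreless. Then $H$ embeds in $\IA(\A_{\Gamma'})$.

Suppose that $\Gamma$ is connected and the centre is trivial. Charney and Vogtmann \cite{CV} define a homomorphism with abelian kernel
$$\Out^0(\A_\Gamma)\to\prod_{[v]\text{ maximal}}\Out(\A_{\mathrm{lk}[v]}).$$
Each coordinate is given by restricting to the retract $\A_{[v]}\times\A_{\mathrm{lk}[v]}$ and then killing $\A_{[v]}$. After shrinking, $H$ embeds in some $\IA(\A_{\mathrm{lk}[v]})$, and induction applies.

If $\Gamma$ is disconnected, write $\A_\Gamma=G_1*\dots*G_k*\F_r$, where the $G_i$ correspond to the components with at least two vertices. After shrinking, $H$ preserves their conjugacy classes, and either embeds in some $\IA(G_i)$ or lies in $\Out(\A_\Gamma,\calG^{(t)})$. In the latter case Proposition \ref{prop:products} applies, since RAAGs have (I) by Lemma \ref{lem:I}.
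\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:raag} and Corollary \ref{cor:raag}]
Let $H<\Out^0(\A_\Gamma)$ be any subgroup such that $H\cap\ker\rho$ is not virtually solvable. By Horbez's Tits alternative \cite{Hor}, $H\cap\ker\rho$ contains a free group $H_0$ of rank two.

For each equivalence class $[v]$ there is a homomorphism $\Out^0(\A_\Gamma)\to\Out(\A_{[v]})$ inducing the corresponding diagonal block on the abelianisation \cite[Proposition 2.1]{GS}. Unless $[v]$ is abelian of size at least $3$, the target is isomorphic to some $\Out(\F_m)$. If the image of $H$ in one of these targets is not virtually abelian, then $H$ involves all finite groups by Corollary \ref{cor:main}.

Otherwise, after shrinking, all diagonal blocks of $H_0$ are trivial. So $H_0$ acts on the abelianisation through a nilpotent group, and it shrinks into $\IA(\A_\Gamma)$. Proposition \ref{prop:IA} and Lemma \ref{lem:involve} now give Theorem \ref{thm:raag}.

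If $\Gamma$ has no abelian class of size at least $3$, then $\rho$ is trivial, which gives one implication of Corollary \ref{cor:raag}. Conversely, the transvections within an abelian class of size $m\geq3$ generate a copy of $\SL_m(\Z)$. This group is not virtually solvable and does not involve all finite groups (see \cite[Section 1.2]{GS}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Let $H<\Out(G)$ be free of rank two. Then $G$ is non-elementary. By Remark \ref{rem:fi} and Lemma \ref{lem:transfer}, we may pass to a characteristic subgroup of finite index and assume that $G$ is special. Let $G=G_1*\dots*G_k*\F_r$ be its Grushko decomposition. The $G_i$ are quasiconvex, hence special and hyperbolic \cite{HW}.

After shrinking, $H$ preserves their conjugacy classes, and either embeds in some $\Out(G_i)$ or lies in $\Out(G,\calG^{(t)})$. In the first case, apply Lemmas \ref{lem:jsj} and \ref{lem:transfer}. In the second, apply Lemma \ref{lem:I} and Proposition \ref{prop:products}.
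\end{proof}

\end{document}
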